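\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\dd{\,\mathrm d}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}
\def\st{\mathrm{st}}
\def\wk{\mathrm{wk}}
\def\cA{\mathcal A}
\newcommand{\jp}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[Landau damping on the line with power-law tails]{Nonlinear Landau damping for the one dimensional Vlasov--Poisson equation near equilibria with power-law tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the unscreened Vlasov--Poisson equation on $\R\times\R$ near an even, analytic, Penrose-stable equilibrium with tail $|v|^{-1-\beta}$, $1<\beta<2$. For small neutral perturbations that are analytic in a cone, the $n$-th derivative of the electric field is $O(t^{-(n+1)/\beta})$. The field approaches an explicit self-similar plasma oscillation, and the distribution function undergoes modified scattering.
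\end{abstract}
\maketitle

\section{Introduction}

Consider electrons on the whole line, with distribution $\mu(v)+f(t,x,v)$, in a uniform ion background. The perturbation solves
\begin{equation}\label{VP}
\pa_tf+v\pa_xf+E\,\pa_v(\mu+f)=0,\qquad \pa_xE=\int_\R f\dd v,\qquad f|_{t=0}=f_0 .
\end{equation}
Nonlinear Landau damping was proved on the torus in \cite{MV}, and on $\R^d$, $d\ge2$, for screened forces in \cite{BMM1,HNR1,HNX}. With the Coulomb force, long plasma waves are damped only weakly, at a rate set by the tail of $\mu$. For the linearized equation see \cite{GS1,GS2} on the line and \cite{BMM2,HNR2,IPWW2} in higher dimensions. The nonlinear results that we know of in the literature treat only the Poisson equilibrium $\widehat\mu(k)=e^{-|k|}$, whose resolvent is explicit: see \cite{IPWW1,NWZ} for $d=3$ and the recent paper \cite{IN} for $d=2$. The case of other equilibria is left open in \cite{IPWW1,NWZ}. On the line there is a further obstacle. Even the screened equation near vacuum loses two derivatives \cite{IRW}, a difficulty overcome by Wei \cite{W}.

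We use Wei's idea to prove nonlinear damping for \eqref{VP} near a class of equilibria whose tails are lighter than that of the Poisson equilibrium. Write $\jp z=1+|z|$ and $D_\lambda=\{z\in\C:|\im z|<\lambda(1+|\re z|)\}$. We assume the following, for some $1<\beta<2$ and $0<\lambda_*\le1/2$.
\begin{itemize}
\item[(A1)] $\mu$ is an even probability density. It is holomorphic and bounded in $D_{\lambda_*}$, and $v^{1+\beta}\mu(v)\to c_*>0$ as $\re v\to+\infty$ in $D_{\lambda_*}$.
\item[(A2)] (Penrose condition.) The function $Z(z)=\int_\R\frac{\mu'(v)}{v-z}\dd v$, $\im z>0$, extended by continuity to $\im z\ge0$, takes no value in $[0,\infty)$.
\end{itemize}
A \emph{classical solution} is a $C^1$ solution such that $E$ and $\jp v^3f$ are bounded on bounded time intervals, and $E,f\to0$ as $|x|\to\infty$ for fixed $(t,v)$.

\begin{theorem}\label{thm}
Assume {\rm(A1)} and {\rm(A2)}. There is $\eps_0>0$ with the following property. Let $f_0$ be real on $\R^2$ and holomorphic in $D_{\lambda_*}^2$, and suppose that for some $\eps\le\eps_0$
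\begin{equation}\label{data}
|f_0(x,v)|\le\eps\jp x^{-3}\jp v^{-5}\ \text{ in }D_{\lambda_*}^2,\qquad \iint_{\R^2}f_0\dd x\dd v=0 .
\end{equation}
Then \eqref{VP} has a unique global classical solution, and the following hold.

{\rm(i)} $\|\pa_x^nE(t)\|_{L^\infty}\le C_n\eps(t+1)^{-(n+1)/\beta}$ for all $n\ge0$ and $t\ge0$.

{\rm(ii)} Let $A=-\iint(x+iv)f_0\dd x\dd v$, $\alpha=\frac\pi2(1+\beta)c_*\big(1-i\cot\frac{\pi\beta}2\big)$ and $\Xi(y)=\frac1{2\pi}\int_\R e^{iky-\alpha|k|^\beta}\dd k$. Then
\[
\lim_{t\to\infty}\ \sup_{x\in\R}\Big|t^{1/\beta}E(t,x)-\re\big[Ae^{-it}\,\Xi(t^{-1/\beta}x)\big]\Big|=0 .
\]

{\rm(iii)} There are real functions $f_\infty(x_0,w)$ and $b(t,x_0,w)$ such that $(x_0,w)\mapsto(x_0+(t+1)w,\,w+b)$ is a bijection of $\R^2$ for each $t$, and
\[
|b|+\jp w^{2+\beta}\big|f(t,x_0+(t+1)w,w+b)-f_\infty(x_0,w)\big|\le C\eps(t+1)^{-1/2}.
\]
\end{theorem}

We add a few comments.
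\begin{itemize}
\item Condition (A2) holds if $\mu'(v)<0$ for $v>0$. Indeed $Z(z)=\int_0^\infty\frac{2v\mu'(v)}{v^2-z^2}\dd v$ is then negative when $z^2\le0$ and is not real otherwise. So the theorem covers the kappa distributions $c_\beta(1+v^2)^{-(1+\beta)/2}$.
\item Since $\Xi(0)\ne0$, the rate $t^{-1/\beta}$ is optimal whenever $A\neq0$. It is not integrable, and it can be arbitrarily close to $t^{-1/2}$.
\item Neutrality is necessary for $E$ to vanish at both ends of the line. Small neutral data of the form polynomial times Gaussian satisfy \eqref{data}. We do not treat Gevrey data, or data analytic only in a strip.
\item The nonlinear gain in the proof is a power of $t^{1-2/\beta}$. The method therefore stops at $\beta=2$, beyond which $\mu$ has finite kinetic energy.
\end{itemize}

A wave with small wave number $k$ is damped at a rate of order $|k|^\beta$. So at time $t$ the field has width $\ell_t=t^{1/\beta}$ and height $1/\ell_t$. We estimate it in a complex cone $|\im x|\lesssim\ell_t+|\re x|$ whose opening decreases slowly in time.

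From \cite{W}, which builds on \cite{CHL,HRV}, we take the description of characteristics by a two-point boundary value problem. Their deviation from straight lines then carries a factor $(t-s)/t$, and this factor, combined with a time-dependent amount of regularity, pays for a lost derivative. The modified moments below come from \cite{NWZ,IN}, and integration by parts against the plasma oscillation is used in \cite{IPWW1,IN}.

Two more ingredients are needed for the full range $\beta<2$. First, we remove the oscillation by a corrector adapted to the speed of each particle. Second, we prove a Lipschitz estimate with a strong norm for the background field and a weak norm for the increment. It is then iterated on decreasing domains of analyticity, in the spirit of \cite{MV}.

From now on we translate time by one, so that the data are given at $t=1$. We fix $\lambda>0$ small in terms of $\mu$ and $\lambda_*$, then $\kappa>0$ small in terms of $\beta$, and finally $\eps_0$. We put $\gamma=4\kappa<\beta-1$. Constants may depend on $\mu,\lambda,\kappa$, except that $C$ is an absolute constant in an exponent $C\kappa$.

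Let $E$ be a given real function, with $E$ and $\pa_xE$ bounded and continuous. Let $f$ solve the first equation of \eqref{VP} with datum $f_0$. Then $|f|\le C_t\jp v^{-2-\beta}$. For $\psi$ holomorphic in $D_{1/2}$ with $\|\psi\|=\sup\jp v^{-2-\gamma}|\psi(v)|<\infty$, define
\[
\bar I=\int_1^tE(s,x-(t-s)v)\dd s,\qquad M[\psi]=\int_\R\psi f\dd v,\qquad R[\psi]=\int_\R\psi\,(f+\mu'\bar I)\dd v .
\]
These functions are continuous. Since $(\pa_t+v\pa_x)(f+\mu'\bar I)=-E\pa_vf$, for $\psi$ of at most linear growth we have
\begin{equation}\label{mom}
\pa_tR[\psi]+\pa_xR[v\psi]=E\,M[\psi'] .
\end{equation}
Let $\widehat\mu(k)=\int e^{-ikv}\mu\dd v$. For $k>0$ define the Green function $G(\tau,k)$ by
\begin{equation}\label{volt}
G(\tau,k)+\int_0^\tau(\tau-s)\,\widehat\mu(k(\tau-s))\,G(s,k)\dd s=\tau e^{-k\tau}.
\end{equation}
Write $G(\tau)=G(\tau,|D|)$, where $|D|$ has symbol $|k|$. Let $E_0=\int_{-\infty}^x\int f_0\dd v\dd x'$ and $j_0=\int vf_0\dd v$, and set
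\begin{gather*}
E^{\rm hom}=\pa_\tau G(t-1)E_0+G(t-1)(2|D|E_0-j_0),\\
\mathcal GQ=\int_1^tG(t-s)(\pa_xQ_1+|D|Q_2)(s)\dd s,\qquad
\mathcal Q(E)=\big(R[v^2-1]-\tfrac12E^2,\ -2R[v]\big).
\end{gather*}
We shall solve $E=E^{\rm hom}+\mathcal G\mathcal Q(E)$.

For $j\in\{1,2,\dots,\infty\}$ let
\[
\lambda_j(t)=\lambda(1+2^{-j}+t^{-\kappa}),\qquad \Omega^j_t=\{|\im x|<\lambda_j(t)(\ell_t+|\re x|)\}.
\]
If $Q$ is continuous on $[1,\infty)\times\R$ and each $Q(t,\cdot)$ extends holomorphically to $\Omega_t^j$, put $\|Q\|_j=\sup_t\sup_{\Omega^j_t}t^{1-\kappa}|Q|$. When this is finite, the extension is jointly continuous by Vitali's theorem.

Now fix $j$ and $t$. For $1\le s\le t$, $z\in\C$, $W\ge1$ and $u\ge0$ write
\begin{gather*}
\sigma=\frac{t-s}t,\qquad r=\ell_s+|\re z|,\qquad
\mathcal O_s=\big\{|\im z|<\tfrac12(\lambda_j(s)+\lambda_j(t))r\big\},\\
W_s=\min(W,\ell_s),\qquad\omega_n(u,l)=\int_0^\infty\frac{k^ne^{-ku}}{1+(kl)^\beta}\dd k,\qquad m_n=\frac{W_s^\beta}s\,\omega_n(u,W_s).
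\end{gather*}
A \emph{field} is a continuous complex function $E(s,z)$, $z\in\mathcal O_s$, together with $C^2$ \emph{correctors} $\xi=\xi_W$, one for each $W\ge1$, all holomorphic in $z$. Linear operations, time cutoffs and support conditions apply to $E$ and its correctors alike. Consider, for all $W\geq1$ and $0\le n\le4$, the bounds
\begin{equation}\label{field}
\begin{gathered}
|\pa_z^nE|\le Ks^{6\kappa}\omega_n(u,\ell_s),\qquad |\pa_z^n(E-\pa_s^2\xi)|\le Ks^{6\kappa}m_n,\\
|\pa_z^n\xi|+|\pa_z^n\pa_s\xi|\le Ks^{6\kappa}\omega_n(u+W,\ell_s).
\end{gathered}
\end{equation}
The least $K$ is the strong norm $\|E\|_\st$ when $u=r$, and the weak norm $\|E\|_\wk$ when $u=\sigma r$. Clearly $\|E\|_\wk\le\|E\|_\st$. The constants in the next two propositions do not depend on $j$ or $t$.

\begin{proposition}\label{lin}
With correctors depending linearly on the field,
\[
\|E^{\rm hom}\|_\st\le C\eps,\qquad\|\mathcal GQ\|_\wk\le C\|Q\|_j,\qquad\|\mathcal GQ\|_\st\le C2^{5i}\|Q\|_i\quad(i<j).
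\]
\end{proposition}

\begin{proposition}\label{nonlin}
Let $E,\widetilde E$ be fields, real on the real axis, with strong norms at most $\sqrt\eps$. Let $\|\psi\|\le1$. Then their moments at time $t$ extend holomorphically to $\Omega^j_t$, where
\[
|R[\psi]|\le C\eps\,t^{-1+\kappa},\qquad|R[\psi]-\widetilde R[\psi]|\le C\sqrt\eps\,t^{-1+\kappa}\|E-\widetilde E\|_\wk .
\]
\end{proposition}

\begin{proof}[Proof of existence and uniqueness in Theorem \ref{thm}]
We have $\omega_0(0,\ell_t)=C/\ell_t$ and $t^{12\kappa}\ell_t^{-2}\le t^{-1}$. So $E^2$, and hence $\mathcal Q(E)$, obeys the same bounds as $R[\psi]$.

Let $Q^0=0$, $E^j=E^{\rm hom}+\mathcal GQ^j$ and $Q^{j+1}=\mathcal Q(E^j)$. We claim that
\begin{equation}\label{iter}
\|Q^j-Q^{j-1}\|_j\le C_1\eps\,64^{1-j}.
\end{equation}
For $j=1$ this follows from the two propositions. Suppose it holds up to $j$, and use the field norms with index $j+1$. Proposition \ref{lin} gives
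\[
\|E^j\|_\st+\|E^{j-1}\|_\st\le C\eps+C\sum_{i\le j}2^{5i}C_1\eps\,64^{1-i}\le C_2\eps\le\sqrt\eps .
\]
Therefore $\|Q^{j+1}-Q^j\|_{j+1}\le C\sqrt\eps\,\|Q^j-Q^{j-1}\|_{j}$, which proves \eqref{iter}. Passing to the limit in the norms with index $\infty$, we obtain
\begin{equation}\label{sol}
E=E^{\rm hom}+\mathcal GQ,\qquad Q=\mathcal Q(E),\qquad\|E\|_\st\le C\eps\ \text{ for every }t .
\end{equation}

We check that $\pa_xE=M[1]$. Put
\[
\mathcal KE=\int_1^t\!\!\int_\R(t-s)\mu(v)E(s,x-(t-s)v)\dd v\dd s,\qquad U=E_0-\int_1^tR[v]\dd s,
\]
and $e=U-\mathcal KE-E$. By \eqref{mom}, $\pa_xU=R[1]$. Integration by parts in $v$ gives $M[1]=R[1]-\pa_x\mathcal KE=\pa_x(E+e)$. All these functions have bounded $x$-derivatives of every order on bounded time intervals. By \eqref{mom} with $\psi=v$,
\[
(\pa_t+|D|)^2U=\pa_xQ_1+|D|Q_2-E\pa_xe,\qquad U(1)=E_0,\quad\pa_tU(1)=-j_0 .
\]
By \eqref{volt} and \eqref{sol}, $E+\mathcal KE$ solves the same problem without the term $E\pa_xe$. Hence
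\[
e=-\int_1^t(t-s)\exp(-(t-s)|D|)(E\pa_xe)\dd s .
\]
The kernel of $\tau\pa_x\exp(-\tau|D|)$ is bounded in $L^1$, so Gronwall's lemma gives $\pa_xe=0$. Thus $(f,E)$ solves \eqref{VP}. It is a classical solution, by \eqref{data}, \eqref{field} and the method of characteristics.

Every classical solution satisfies $\pa_tE=-\int vf\dd v$, by the continuity equation and the condition at infinity. Let $(\tilde f,\widetilde E)$ be a second one. Then $g=\tilde f-f$ solves $\pa_tg+v\pa_xg+\widetilde E\pa_vg=(E-\widetilde E)\pa_v(\mu+f)$, and $\jp v^3\pa_v(\mu+f)$ is bounded on bounded time intervals. Gronwall's lemma for $\|\jp v^3g\|_{L^\infty}+\|E-\widetilde E\|_{L^\infty}$ gives uniqueness.
\end{proof}

Proposition \ref{lin} is proved in Section 2 and Proposition \ref{nonlin} in Section 3. Statements (i)--(iii) are proved in Section 4.

\section{Estimate for the weight functions and the Green function}

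Since $1<\beta<2$, the weights satisfy
\begin{equation}\label{om}
\omega_0(u,l)\approx(u+l)^{-1},\qquad\omega_n(u,l)\approx u^{\beta-1-n}(u+l)^{-\beta}\quad(n\ge1).
\end{equation}
In particular $u\,\omega_{n+1}(u,l)\lesssim\omega_n(u,l)$. A change of variable gives
\begin{equation}\label{scal}
\omega_n(\theta u,l)\le\theta^{-n-1}\omega_n(u,l),\qquad0<\theta\le1 .
\end{equation}

\begin{lemma}\label{weights}
For $k>0$, $W\ge1$, $s\ge1$ and fixed $c>0$,
\begin{gather}
\frac{\min(1,kW)^2}{1+(k\ell_s)^\beta}+\frac{e^{-ckW}}s\lesssim\frac{W_s^\beta}{s\,(1+(kW_s)^\beta)},\label{symb}\\
W^2\omega_{n+2}(u+W,\ell_s)+\frac{\ell_s}s\,\omega_{n+1}(u+W,\ell_s)+\frac1s\,\omega_n(u+W,\ell_s)\lesssim m_n .\label{wm}
\end{gather}
If $|\chi^{(i)}(s)|\lesssim s^{-i}$ for $i\le2$, multiplication by $\chi$ is bounded in both field norms.
\end{lemma}

\begin{proof}
The second term in \eqref{symb} is controlled because $1\le W_s\le W$. For the first term there is nothing to prove if $W\ge\ell_s$. If $W\le\ell_s$, it is at most $\min(1,kW)^\beta/(sk^\beta)=\min(k^{-\beta},W^\beta)/s$. For \eqref{wm}, use $(kW)^2e^{-kW}\lesssim\min(1,kW)^2$ and $k\ell_s\le1+(k\ell_s)^\beta$, and integrate \eqref{symb} against $k^ne^{-ku}$. The last assertion follows from \eqref{wm} and the identity $\chi E-\pa_s^2(\chi\xi)=\chi(E-\pa_s^2\xi)-2\chi'\pa_s\xi-\chi''\xi$.
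\end{proof}

\begin{lemma}\label{lemZ}
$Z$ extends holomorphically to $\{\im z>-\lambda_*(1+|\re z|)\}$, and $Z(-\bar z)=\overline{Z(z)}$. For some $\theta_0>0$,
\[
z^2Z(z)=1-2i\alpha z^{-\beta}+o(|z|^{-\beta}),\qquad|z|\to\infty,\quad-\theta_0\le\arg z\le\pi/2 .
\]
\end{lemma}

\begin{proof}
The extension is obtained by lowering the contour in $v$, and the symmetry holds because $\mu$ is even. From $Z(z)=\int\mu(v)(v-z)^{-2}\dd v$ we get
\[
z^2Z(z)-1=2\int_0^\infty\mu(v)\frac{v^2(3z^2-v^2)}{(z^2-v^2)^2}\dd v .
\]
Let $\theta_0=\frac14\arctan\lambda_*$ and rotate the contour to $\arg v=-2\theta_0$. There $|z^2-v^2|\gtrsim|z|^2+|v|^2$. Rescale $v$ by $|z|$. By dominated convergence, replacing $\mu$ by $c_*v^{-1-\beta}$ causes an error $o(|z|^{-\beta})$. The resulting integral is holomorphic and homogeneous in $z$, so it equals $\zeta z^{-\beta}$ for a constant $\zeta$.

On the real axis $\im Z=\pi\mu'$, whence $\im\zeta=-\pi(1+\beta)c_*$. On the imaginary axis $Z$ is real, whence $\zeta e^{-i\pi\beta/2}\in\R$. These two facts give $\zeta=-2i\alpha$.
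\end{proof}

As in \cite{BMM2,HNR2}, we split $G$ into two poles and a remainder. Here we need complex wave numbers. Let $L=\pa_\tau^2+1$ and $d=\min(|k|,|k|^\beta)$.

\begin{lemma}\label{green}
There are $\phi,c>0$ such that $G(\tau,\cdot)$ extends holomorphically to $\Sigma=\{k\ne0:|\arg k|\le\phi\}$, with
\begin{equation}\label{G}
\begin{aligned}
|\pa_\tau^nG|&\lesssim\jp k^{n-1}e^{-cd\tau}&&(n\le2),\\
|\pa_\tau^nLG|&\lesssim\jp k^n\big(d\,e^{-cd\tau}+|k|e^{-c|k|\tau}\big)&&(n\le1).
\end{aligned}
\end{equation}
For fixed $p>0$ and $k=p\tau^{-1/\beta}$, as $\tau\to\infty$,
\begin{equation}\label{Glim}
G=\re\big(ie^{-i\tau-\alpha p^\beta}\big)+o(1),\qquad\pa_\tau G=\re\big(e^{-i\tau-\alpha p^\beta}\big)+o(1).
\end{equation}
\end{lemma}

\begin{proof}
For $k,\tau>0$, Laplace inversion in \eqref{volt} gives
\begin{equation}\label{inv}
G(\tau,k)=\frac k{2\pi}\int_{\im z=1}\frac{e^{-ikz\tau}}{(1-iz)^2(k^2-Z(z))}\dd z .
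\end{equation}
Let $\Gamma_\theta=\{\im z=-\theta(1+|\re z|)\}$. By (A2) and Lemma \ref{lemZ}, we can fix $\theta\le\theta_0/2$ so that $|Z|\approx\jp z^{-2}$ on and above $\Gamma_\theta$. Take $\phi\le\theta/8$ so small that $\re(\alpha k^\beta)\gtrsim|k|^\beta$ in $\Sigma$.

\emph{Low frequencies.} Let $|k|\le2k_0$, with $k_0$ small. At the two ends of $\Gamma_\theta$ we have $\arg Z\to\pm2\arctan\theta$. Hence on $\Gamma_\theta$
\begin{equation}\label{den}
|(1-iz)^2(k^2-Z)|\gtrsim1+|k|^2\jp z^2,\qquad\im(kz)\le-c|k|\jp z .
\end{equation}
A zero of $k^2-Z$ above $\Gamma_\theta$ has $|z|\approx1/|k|$, so it satisfies $(kz)^2=1+O(|k|^\beta)$. By Rouch\'e's theorem there is exactly one in each disc $|kz\mp1|<\theta/8$. Call these zeros $\nu_\pm(k)/k$. Lemma \ref{lemZ} gives $\nu_+=1-i\alpha k^\beta(1+o(1))$ and $\nu_-(k)=-\overline{\nu_+(\bar k)}$, and $Z'=-2z^{-3}(1+o(1))$ at both zeros. Moving the contour, we find
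\[
G=a_+(k)e^{-i\nu_+\tau}+a_-(k)e^{-i\nu_-\tau}+G^r,\qquad a_\pm(k)\to\pm\tfrac i2\ \text{ as }k\to0,
\]
where $G^r$ is the integral \eqref{inv} taken over $\Gamma_\theta$. The pole terms satisfy \eqref{G}, because $\im\nu_\pm\le-c|k|^\beta$ and $|1-\nu_\pm^2|\lesssim|k|^\beta$.

\emph{High frequencies.} Let $|k|\ge k_0$. For large $|z|$ we have $|Z|\le k_0^2/2$. On the remaining compact part of $\{\im z\ge0\}$, $Z$ stays away from $[0,\infty)$. So there is $\theta'>0$ such that, after decreasing $\phi$, $|k^2-Z|\gtrsim|k|^2$ on and above $\Gamma_{\theta'}$. Then \eqref{den} holds on $\Gamma_{\theta'}$, and $G=G^r$ with this contour.

Both representations are holomorphic in $k$ and agree for real $k\in(k_0,2k_0)$, so they define the extension. In both cases \eqref{den} gives $|G^r|\lesssim\jp k^{-1}e^{-c|k|\tau}$. Since $1-k^2z^2=(1-z^2Z)-z^2(k^2-Z)$,
\[
LG^r=\pa_\tau^2(\tau e^{-k\tau})+\frac k{2\pi}\int\frac{(1-z^2Z)\,e^{-ikz\tau}}{(1-iz)^2(k^2-Z)}\dd z .
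\]
The factor $1-z^2Z=O(\jp z^{-\beta})$ is integrable. With \eqref{den}, this proves the second line of \eqref{G}. The bound on $\pa_\tau^2G=LG-G$ follows, and the bound on $\pa_\tau G$ follows by interpolation on $[\tau,\infty)$. Finally \eqref{den} gives $|G^r|+|\pa_\tau G^r|\lesssim1/\tau$, and the pole terms give \eqref{Glim}.
\end{proof}

We take $\lambda$ small compared with $\lambda_*$, $\phi$ and $c$. Let $T_m$ denote either of the Fourier multipliers with symbols $m(|k|)$ and $i\operatorname{sgn}(k)m(|k|)$.

\begin{lemma}\label{mult}
Let $m$ be holomorphic in $\Sigma$ and let $q\ge0$. Assume that $|m(k)|e^{q|k|}\le m^*(|k|)$, where $m^*(\rho)/\rho$ is bounded by a polynomial. Let $g$ be holomorphic with $|g|\le1$ in $\{|\im z|<\lambda'(l+|\re z|)\}$, where $\lambda'\le4\lambda$. Then $T_mg$ extends holomorphically to the set where $u_*=\lambda'(l+|\re x|)+q-|\im x|$ is positive, and
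\[
|T_mg(x)|\lesssim\int_0^\infty m^*(\rho)e^{-c\rho u_*}\frac{\dd\rho}\rho .
\]
On the real line, $\|T_m\|_{L^p\to L^\infty}\lesssim\int_0^\infty m^*(\rho)\rho^{1/p-1}\dd\rho$ for $1\le p\le\infty$.
\end{lemma}

\begin{proof}
Replacing $m$ by $me^{-\delta k}$ and letting $\delta\to0$, we may assume that $m^*$ decays exponentially. The kernel of $T_m$ is a combination of $K(\pm x)$, where $K(z)=\int_0^\infty m(k)e^{ikz}\dd k$. By symmetry we treat $K(x)$. Rotate the $k$ integral to the ray $\arg k=\phi\operatorname{sgn}\re z$. If $u\ge0$ and $\im z\ge u-\lambda'|\re z|$, this gives
\begin{equation}\label{ker}
|K(z-iq)|\le\int_0^\infty m^*(\rho)e^{-c\rho(u+|\re z|)}\dd\rho .
\end{equation}
In $\int K(x-x')g(x')\dd x'$, move $x'$ to the curve $\im x'=-\lambda'(l+|\re x'|)$, approached from inside the domain of $g$. Then $z=x+iq-x'$ satisfies $\im z\ge u_*-\lambda'|\re z|$. Integrating \eqref{ker} in $\re z$ proves the first claim. The second follows from \eqref{ker} with $q=u=0$ and Minkowski's inequality.
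\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
Let $\Pi$ have symbol $2e^{-W|k|}-e^{-2W|k|}$, and choose $\xi_W=-\Pi E$. With $L=\pa_s^2+1$,
\[
E-\pa_s^2\xi=(1-\Pi)E+\Pi LE .
\]
In $\Sigma$ we have $|\Pi|\lesssim e^{-cW|k|}$ and $|1-\Pi|\lesssim\min(1,W|k|)^2$.

Let $E=\mathcal GQ$ with $\|Q\|_i\le1$ and $i\le j$. Since $G(0)=0$ and $\pa_\tau G(0)=1$, the functions $\pa_sE$ and $LE-\pa_xQ_1-|D|Q_2$ are obtained from $E$ by replacing $G$ with $\pa_\tau G$ and $LG$. To estimate them at time $s$, apply Lemma \ref{mult} to $Q(s')$ with
\[
\lambda'=\lambda_i(s),\qquad l=\ell_{s'},\qquad q=\lambda'(\ell_s-\ell_{s'}),\qquad u_*=\lambda_i(s)r-|\im z| .
\]
For $\tau=s-s'$ we have $q\le3\lambda\min(\tau,\tau^{1/\beta})$. Thus $q|k|\le3\lambda\min(|k|\tau,1+d\tau)$, and $e^{q|k|}$ is absorbed by the exponentials in \eqref{G}. Moreover
\[
\int_1^s(s')^{-1+\kappa}e^{-c\theta(s-s')}\dd s'\lesssim s^{-1+\kappa}\min(s,1/\theta),\qquad\theta>0 .
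\]
After integration in $s'$, the majorants $m^*(k)$ for $E$, $\pa_sE$ and $LE$ are therefore bounded by constants times
\begin{equation}\label{three}
\frac{s^\kappa k}{1+(k\ell_s)^\beta},\qquad\frac{s^\kappa k\jp k}{1+(k\ell_s)^\beta},\qquad\frac{s^\kappa k}s .
\end{equation}
Each derivative $\pa_z$ adds a factor $k$, and $\Pi$ absorbs the factor $\jp k$. By \eqref{symb} and \eqref{scal}, the bounds \eqref{field} hold with $u=u_*$ and with $Cs^\kappa$ in place of $Ks^{6\kappa}$.

By concavity, $1-(s/t)^\kappa\ge\kappa\sigma$. Hence
\begin{equation}\label{gain}
\lambda_j(s)-\lambda_j(t)\ge\lambda\kappa s^{-\kappa}\sigma .
\end{equation}
So in $\mathcal O_s$ we have $u_*\gtrsim s^{-\kappa}\sigma r$ if $i=j$, and $u_*\gtrsim2^{-i}r$ if $i<j$. The two bounds on $\mathcal GQ$ now follow from \eqref{scal}.

By \eqref{data}, $|E_0|+|j_0|\lesssim\eps\jp x^{-2}$ in $D_{\lambda_*}$. For $E_0$ this uses neutrality and integration along horizontal half-lines. Thus $E_0$ and $j_0$ are derivatives of holomorphic functions bounded by $C\eps$. Apply Lemma \ref{mult} to these primitives with $\lambda'=4\lambda$, $l=2$ and $q=4\lambda(\ell_s-1)$. In $\mathcal O_s$ we have $u_*\ge\lambda(r+1)$, which leaves a spare factor $e^{-ck}$. With this factor, \eqref{G} gives the majorants \eqref{three}, multiplied by $\eps$, for $E^{\rm hom}$. Hence $\|E^{\rm hom}\|_\st\lesssim\eps$.
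\end{proof}

\section{Estimate of the velocity moments}

Fix $j$ and $t>1$. Primes on functions of $s$ denote $s$-derivatives. For $(x,w)\in\C^2$ let
\[
x_0=x-tw,\qquad\bar X(s)=x_0+sw,\qquad W=1+|\re w|,\qquad r=r_s=\ell_s+|\re\bar X(s)| .
\]
We always use the corrector $\xi_W$ with this $W$. Call $(x,w)$ \emph{admissible} if
\[
|\im w|<\lambda_j(t)(|\re w|+\ell_t/t),\qquad|\im\bar X(s)|<\lambda_j(t)\,r_s\quad(1\le s\le t).
\]
This is an open condition. For $S\ge1$, the integral $\int_S^{4S}\dd s/r$ is bounded by $3S/\ell_S$ and by $C\log(2+S|\re w|/\ell_S)/|\re w|$. Hence
\begin{equation}\label{pass}
\int_S^{4S}\frac{\dd s}r\lesssim\frac{\log2S}{W_S}\ \text{ if }W\ge2,\qquad\int_S^{4S}\frac{W_s^\beta}{s\,r}\dd s\lesssim\frac{\log2S}{\ell_S}\ \text{ for all }W .
\end{equation}

Following \cite{W}, we consider the boundary value problem
\begin{equation}\label{bvp}
X''=E(s,X),\qquad X(t)=x,\qquad X(1)-X'(1)=x_0 .
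\end{equation}
We look for $X=\bar X+Y$ with $Y$ in the convex set
\[
\mathcal Y=\big\{Y\in W^{2,\infty}:\ Y(t)=0,\ Y(1)=Y'(1),\ |Y'|\le c_0s^{7\kappa}/\ell_s,\ |Y''|\le c_0s^{7\kappa}/r\big\}.
\]
This set is complete for the norm $\sup|Y'|$. Integrating from $1$ if $s\le t/2$, and from $t$ otherwise, we get
\[
|Y|\lesssim c_0\sigma s^{1+7\kappa}/\ell_s\le c_0\sigma s^{-\kappa}\ell_s .
\]
By \eqref{gain} we can fix $c_0\le\lambda/4$ so small that $X(s)\in\mathcal O_s$ and $\ell_s+|\re X|\approx r$. We also have
\begin{equation}\label{speed}
|X'|\lesssim|\re w|+\ell_s/s\le W,\qquad|X''|\le\ell_s/s .
\end{equation}

\begin{lemma}\label{osc}
Let $Y\in\mathcal Y$, $X=\bar X+Y$ and $n\le2$. Assume \eqref{field} with $K=1$, for $u=r$ or $u=\sigma r$. There are functions $A_0,A_1,A_2$ such that for all $\Theta\in W^{2,\infty}$ and $1\le s_1\le s_2\le t$,
\begin{multline}\label{ibp}
\int_{s_1}^{s_2}\Theta\,\pa_z^nE(s,X)\dd s=\big[\Theta(A_2'+A_1)-\Theta'A_2\big]_{s_1}^{s_2}\\
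+\int_{s_1}^{s_2}(\Theta''A_2-\Theta'A_1+\Theta A_0)\dd s,
\end{multline}
and
\begin{equation}\label{Abd}
\begin{gathered}
|A_2|+|A_2'|+|A_1|\lesssim s^{6\kappa}\omega_n(u+W,\ell_s),\\
|A_1|\lesssim s^{6\kappa}|X'|\,\omega_{n+1}(u+W,\ell_s),\qquad|A_0|\lesssim s^{6\kappa}m_n .
\end{gathered}
\end{equation}
If $n=1$, then also $|A_1|\lesssim s^{6\kappa}m_0/W$. If $u=r$, then
\begin{equation}\label{prim}
\Big|\int_{s_1}^{s_2}\Theta\,\pa_z^nE(s,X)\dd s\Big|\lesssim|\Theta(s_1)|\frac{s_1^{7\kappa}}{\ell_{s_1}^{n+1}}+\int_{s_1}^{s_2}|\Theta'|\frac{s^{7\kappa}}{\ell_s^{n+1}}\dd s .
\end{equation}
\end{lemma}

\begin{proof}
Evaluating at $(s,X(s))$, set
\[
A_2=\pa_z^n\xi,\quad A_1=-2X'\pa_z^{n+1}\xi,\quad A_0=\pa_z^n(E-\pa_s^2\xi)+(X')^2\pa_z^{n+2}\xi+X''\pa_z^{n+1}\xi .
\]
The chain rule gives $\pa_z^nE=A_2''+A_1'+A_0$, hence \eqref{ibp}. The bounds follow from \eqref{field}, \eqref{speed} and \eqref{wm}.

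If $u=r$, then $m_n\approx W_s^\beta s^{-1}r^{-n-1}$. Take $\Theta=1$ in \eqref{ibp} and sum \eqref{pass} over dyadic intervals. This proves \eqref{prim} for $\Theta=1$. One integration by parts gives the general case.
\end{proof}

\begin{lemma}\label{char}
There is $\eta_0>0$ such that, if $\eta=\|E\|_\st\le\eta_0$ and $(x,w)$ is admissible, then \eqref{bvp} has a unique solution with $Y\in\mathcal Y$. It is holomorphic in $(x,w)$ and along complex lines of fields, and
\begin{equation}\label{Y}
s^{-1}|Y|+|Y'|\lesssim\eta s^{7\kappa}/\ell_s,\qquad|Y''|\lesssim\eta s^{7\kappa}/r .
\end{equation}
Let $h=\pa_zE(s,X)$. Define $y_1$ by $y_1''=hy_1$, $y_1(1)=y_1'(1)=1$, and let $y_2(s)=y_1(s)\int_s^ty_1^{-2}$. Then
\begin{equation}\label{jac}
|y_1'-1|\lesssim\eta,\qquad|y_1|\approx s,\qquad|y_2|\lesssim\sigma,\qquad|y_2'|\lesssim1/s .
\end{equation}
Put $a=Y'(1)$, $b=Y'(t)$ and $b_w=\pa_wb$, with $x$ held fixed. Then $1+b_w=t/y_1(t)$. In particular $|b_w|\le1/2$.
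\end{lemma}

\begin{proof}
For $Y\in\mathcal Y$ let $P(s)=\int_s^tE(s',\bar X+Y)\dd s'$. Define $\mathcal TY$ by $\mathcal TY(t)=0$ and
\[
(\mathcal TY)'(s)=\frac1t\Big(P(1)+\int_1^tP\Big)-P(s).
\]
Then $\mathcal TY(1)=(\mathcal TY)'(1)$, and the fixed points of $\mathcal T$ are the solutions of \eqref{bvp}. By \eqref{prim}, $|P|\lesssim\eta s^{7\kappa}/\ell_s$. So $\mathcal TY$ satisfies \eqref{Y} and lies in $\mathcal Y$.

Since $2/\beta-7\kappa>1$, \eqref{prim} with $n=1$ gives
\begin{equation}\label{contr}
\Big|\int_{s_1}^{s_2}\Theta\,\pa_zE(s,\bar X+Y)\dd s\Big|\lesssim\eta\big(|\Theta(1)|+\sup|\Theta'|\big).
\end{equation}
Apply this with $\Theta=Y_1-Y_2$ along the segment joining $Y_1,Y_2\in\mathcal Y$. It shows that $\mathcal T$ is a contraction. The iterates starting from $0$ are holomorphic in the parameters, so the limit is too.

Taking $\Theta=y_1$ in \eqref{contr} gives $|y_1'-1|\lesssim\eta$, and the rest of \eqref{jac} follows. We have $y_2''=hy_2$, $y_2(t)=0$ and $y_1'y_2-y_1y_2'=1$, so $y_2(1)-y_2'(1)=1$. Differentiating \eqref{bvp} gives $\pa_wX=-ty_2$. Hence $1+b_w=-ty_2'(t)=t/y_1(t)$.
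\end{proof}

Let $I=b-a=\int_1^tE(s,X)\dd s$ and $\bar I=\int_1^tE(s,\bar X)\dd s$. For $\|\psi\|\le1$ define
\begin{align*}
\mathcal N_0&=\psi(w+b)\,f_0(x_0+w+a,w+a)\,(1+b_w),\\
\mathcal N_1&=\psi(w+b)\big(\mu(w+a)-\mu(w)\big),\\
\mathcal N_2&=\mathcal N_1-\psi(w)\mu'(w)a-\mu'(w)\int_0^b\big(\psi(w+p)-\psi(w)\big)\dd p,\\
\mathcal N&=\mathcal N_0+\mathcal N_1b_w+\mathcal N_2-\psi(w)\mu'(w)(I-\bar I).
\end{align*}
All arguments of $\psi,\mu,f_0$ lie in $D_{4\lambda}$. There Cauchy's estimates give $|\mu^{(n)}|\lesssim\jp v^{-1-\beta-n}$ and $|\psi^{(n)}|\lesssim\jp v^{2+\gamma-n}$, and $\nabla f_0$ obeys the bound in \eqref{data} up to a constant.

\begin{lemma}\label{rep}
Let $\|E\|_\st\le\eta_0$ and $x\in\Omega^j_t$. Choose $p\in\R$ with $|p|<\lambda_j(t)$ and $|\im x-p\re x|<\lambda_j(t)\ell_t$. Then
\begin{equation}\label{R}
\mathcal R(E)=\int_{x/t+(1+ip)\R}\mathcal N\dd w
\end{equation}
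is independent of $p$, and it is holomorphic in $x$ and along complex lines of fields. If $x$ is real and $E$ is real on the real axis, then $\mathcal R(E)=R[\psi](t,x)$.
\end{lemma}

\begin{proof}
The allowed values of $p$ form a nonempty open interval. Put $q=(\im x-p\re x)/t$. On the contour, $\im w=p\re w+q$ and $\im\bar X(s)=p\re\bar X(s)+qs$. Since $s\ell_t/t\le\ell_s$, the pair $(x,w)$ is admissible. Also $|\mathcal N|\le C_tW^{\gamma-\beta}$, and $\beta-\gamma>1$. Cauchy's theorem gives independence of $p$. A given $p$ remains allowed for nearby $x$, so dominated convergence gives holomorphy.

In the real case take $p=0$. Then $w\mapsto v=w+b$ is an increasing diffeomorphism of $\R$, and $\mu+f$ is constant along $X$. So
\[
R[\psi]=\int\Big\{\mathcal N_0+\psi(w+b)\big(\mu(w+a)-\mu(w+b)\big)(1+b_w)+\psi(w)\mu'(w)\bar I\Big\}\dd w .
\]
Let $B=\int_0^b\psi(w+p)(\mu(w+p)-\mu(w))\dd p$, which vanishes as $|w|\to\infty$. Direct differentiation gives
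\[
\frac{\mathrm dB}{\mathrm dw}=\psi(w+b)\big(\mu(w+b)-\mu(w)\big)(1+b_w)-\mu'(w)\int_0^b\psi(w+p)\dd p .
\]
Hence the integrand above equals $\mathcal N-\mathrm dB/\mathrm dw$.
\end{proof}

We now estimate the derivative of $\mathcal R$. In Lemmas \ref{back}--\ref{dR} we fix $1\le S\le t$ and assume the following.
\begin{itemize}
\item $\eta=\|E\|_\st\le\eta_0/2$, and $E$ is supported in $s\le4S$.
\item $\delta E$ is a field with $\|\delta E\|_\st<\infty$ and $\|\delta E\|_\wk\le1$, supported in $J=[S,4S]\cap[1,t]$.
\end{itemize}
The symbol $\delta$ denotes the derivative at $E$ in the direction $\delta E$. We write $\lessapprox$ for an inequality up to a factor $CS^{C\kappa}$, and we set
\[
\ell=\ell_S,\qquad\Delta=\frac S{\ell^2},\qquad\Delta_*=\Delta^{1-\beta/2},\qquad\cA=W_S^\beta\int_1^t\frac{\dd s}{s\,r}+\frac{W_S^{\beta-1}}t .
\]
Note that $1/\ell\le\Delta\le\Delta^{1/2}\le\Delta_*=S^{-(2-\beta)^2/(2\beta)}$.

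\begin{lemma}\label{back}
We have
\begin{gather}
|a|\lessapprox\eta\cA,\qquad|b|\lessapprox\eta\big(\cA+\mathbf 1_{t\le4S}/\ell\big),\qquad|b_w|\lessapprox\eta\cA\,S/\ell,\label{ab}\\
|Y(s)|\lessapprox\eta\big(S\sigma\cA+1/\ell\big)\qquad(s\in J).\label{Yf}
\end{gather}
If $\Theta\in W^{2,\infty}$ and $\Theta(t)=0$, then
\begin{equation}\label{Th}
\Big|\int_1^t\Theta h\dd s\Big|\lessapprox\eta\cA\sup_{s\le4S}\Big(\frac{|\Theta|}{\ell_s}+|\Theta'|+\frac{s|\Theta''|}{\ell_s}\Big).
\end{equation}
\end{lemma}

\begin{proof}
We use \eqref{ibp} with $u=r$. For $s\le4S$, the integrals of $m_0$ and of $1/(sr)$ are $O(\cA)$. Boundary terms at $s=1$ carry a factor $(r_1+W)^{-1}$. This is $O(\cA)$: use the integral over $[1,2]$ if $t\ge2$, and $\cA\ge1/t$ otherwise.

We have $a=-\int\sigma E$ and $b=\int(s/t)E$. In both cases $|\Theta|\le1$, $|\Theta'|=1/t$ and $\Theta''=0$. Every term of \eqref{ibp} is then $\lessapprox\eta\cA$, except $(A_2'+A_1)(t)$ in the case of $b$. That term is $\lessapprox\eta\mathbf 1_{t\le4S}/\ell$.

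Next, $Y(s)=-\int_1^t\Theta(s')E\dd s'$ with $\Theta(s')=\min(s,s')(t-\max(s,s'))/t\le s\sigma$. Apply \eqref{ibp} on $[1,s]$ and on $[s,t]$. The boundary terms at $s$ and $t$ are bounded in total by $|A_2(s)|+|A_2(t)|\lessapprox\eta/\ell$. The boundary term at $1$, the integral of $\Theta A_0$, and $\sigma\int_1^s|A_1|$ are $\lessapprox\eta S\sigma\cA$. Finally, \eqref{speed} gives
\[
\int_s^t|A_1|\lessapprox\eta\int_J\frac{|\re w|+\ell/S}{r^2}\dd s'\lesssim\frac\eta\ell .
\]
This proves \eqref{Yf}.

For \eqref{Th} take $n=1$. Then $|A_2|\lessapprox\eta r^{-2}$, $|A_1|\lessapprox\eta m_0$ and $|A_0|\lessapprox\eta m_0/\ell_s$. The boundary term at $t$ is $\lessapprox\eta|\Theta'(t)|\ell_t^{-2}$, and $\ell_t^{-2}\le\cA$. This gives \eqref{Th}.

Finally $|b_w|\lesssim|y_1(t)-t|/t=|\int\sigma y_1h\dd s|$. Apply \eqref{Th} with $\Theta=\sigma y_1$, for which $|\Theta|\lesssim s$ and $|\Theta'|+|\Theta''|\lesssim1$.
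\end{proof}

\begin{lemma}\label{ints}
Take $u=\sigma r$ and let $N=\int_Jm_0\dd s$. Then
\begin{gather}
\int_J\sigma m_0\lessapprox\frac1\ell,\qquad N\lessapprox\min\Big(\Delta^{1/2},\frac{W_S^\beta}\ell\Big),\qquad\int_J\frac Sr\,m_0\lessapprox\Delta_*,\label{i1}\\
\frac N{\ell W}+\frac1\ell\int_Jm_1+\int_J\frac{\omega_1(u+W,\ell)}r\lessapprox\Delta_*\cA .\label{i2}
\end{gather}
\end{lemma}

\begin{proof}
On $J$ we have $m_0\approx W_S^\beta/(S(\sigma r+W_S))$. The first bound in \eqref{i1} is therefore \eqref{pass}. Where $t-s\le\sqrt S$ use $m_0\lesssim1/\ell$, and elsewhere use $\sigma\gtrsim S^{-1/2}$ and the first bound. This gives $N\lessapprox\sqrt S/\ell=\Delta^{1/2}$. From $\sigma r+W_S\ge\sigma\ell+1$ we get $N\lessapprox W_S^\beta/\ell$.

It follows that $\int_JSm_0/r\lessapprox W_S^\beta\Delta$, which suffices if $W\le2$. If $W\ge2$, then $m_0\lesssim W_S^{\beta-1}/S$ and \eqref{pass} also give the bound $W_S^{\beta-2}$. Since $(W_S^\beta\Delta)^{1-\beta/2}(W_S^{\beta-2})^{\beta/2}=\Delta_*$, we obtain \eqref{i1}.

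For \eqref{i2}, first let $t\ge8S$. Then $u\ge r/2$. Hence $N+\ell\int_Jm_1\lesssim\cA$ and $\omega_1(u+W,\ell)\lesssim\Delta/S$, which is enough.

Now let $t\le8S$. Then $u\ge(t-s)\ell/(8S)$ and $\ell^{-2}\le8\Delta/t$. The function $\omega_1(\cdot,W_S)$ is decreasing with integral $C/W_S$, so $\int_Jm_1\lesssim W_S^{\beta-1}/\ell$. The first two terms of \eqref{i2} are thus $\lessapprox W_S^{\beta-1}\ell^{-2}\lesssim\Delta\cA$. For the third term use $\omega_1(u+W,\ell)\lesssim(1+u)^{\beta-2}/S$. The set $\{u\ge\Delta^{-1/2}\}$ contributes $O(\Delta_*\cA)$. Its complement has length $O(\Delta^{-1/2}S/\ell)$ and contributes $O(\Delta^{-1/2}\ell^{-2})=O(\Delta^{1/2}\cA)$.
\end{proof}

\begin{lemma}\label{var}
We have
\[
|\delta a|\lessapprox1/\ell,\qquad|\delta b|\lessapprox N+1/\ell,\qquad|\delta b_w|\lessapprox\Delta_*,\qquad|\delta(I-\bar I)|\lessapprox\eta\Delta_*\cA .
\]
\end{lemma}

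\begin{proof}
Whenever \eqref{ibp} is applied to $\delta E$, we take $u=\sigma r$.

\emph{Step 1: the trajectory.} Since $\delta X''=h\,\delta X+\delta E(s,X)$, with homogeneous boundary conditions,
\[
\delta X=-y_2\Phi_1-y_1\Phi_2,\qquad\delta X'=-y_2'\Phi_1-y_1'\Phi_2,
\]
where $\Phi_1(s)=\int_1^sy_1\delta E$ and $\Phi_2(s)=\int_s^ty_2\delta E$. On $J$ we have $|h|\lessapprox r^{-2}\le1/S$. By \eqref{ibp} with $n=0$, \eqref{jac} and \eqref{i1},
\[
|\Phi_1(s)|\lessapprox\mathbf 1_{s\ge S}\,S\Big(\frac1\ell+\int_{J\cap[1,s]}m_0\Big),\qquad|\Phi_2(s)|\lessapprox\frac1\ell+\int_J\sigma m_0\lessapprox\frac1\ell .
\]
As $\sigma$ is decreasing in $s$, it follows that
\begin{equation}\label{dX}
|\delta X|\lessapprox\frac s\ell,\qquad|\delta X'|\lessapprox N+\frac1\ell,\qquad\sigma|\delta X'|+|\delta X''|\lessapprox\frac1\ell .
\end{equation}
This gives the bounds on $\delta a=\delta X(1)$ and $\delta b=\delta X'(t)$.

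\emph{Step 2: the Jacobian.} Integrate the identity $(y_2\,\delta y_1'-y_2'\,\delta y_1)'=y_1y_2\,\delta h$ and use $1+b_w=t/y_1(t)$. We get
\[
\delta b_w=-(1+b_w)\int_1^ty_1y_2\big(\pa_z\delta E+\delta X\,\pa_z^2E\big)\dd s .
\]
For the second term take $\Theta=y_1y_2\,\delta X$. By \eqref{jac} and \eqref{dX}, $|\Theta(1)|\lessapprox1/\ell$ and $|\Theta'|\lessapprox s/\ell$. So \eqref{prim} bounds this term by $\ell^{-1}(1+\int_1^{4S}s\ell_s^{-3}\dd s)\lesssim\Delta$, up to a factor $CS^{C\kappa}$.

For the first term use \eqref{ibp} with $n=1$ and $\Theta=y_1y_2$. On $J$,
\[
|\Theta|\lesssim S\sigma,\qquad|\Theta'|\lesssim1,\qquad|\Theta''|\lessapprox S\sigma r^{-2}+1/S .
\]
Here the factor $\sigma$ pays for the derivative: by \eqref{om} and \eqref{i1},
\begin{equation}\label{pay}
\int_JS\sigma m_1\lesssim\int_J\frac{S\sigma}u\,m_0=\int_J\frac Sr\,m_0\lessapprox\Delta_* .
\end{equation}
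Next, $\int|\Theta'A_1|\lessapprox N$. Since $\omega_1(u+W,\ell)\lesssim1/(\ell(u+W))$, we have $\int|\Theta''A_2|\lessapprox\Delta^2+1/\ell$, and the boundary terms are $\lessapprox1/\ell$. Hence $|\delta b_w|\lessapprox\Delta_*$.

\emph{Step 3: the difference $I-\bar I$.} We have
\[
\delta(I-\bar I)=\int_1^th\,\delta X\dd s+\int_0^1\!\!\int_1^tY\,\pa_z\delta E(s,\bar X+\theta Y)\dd s\dd\theta .
\]
By \eqref{Th} and \eqref{dX}, the first integral is $\lessapprox\eta\Delta^{1/2}\cA$. For the second, note that $\theta Y\in\mathcal Y$, and use \eqref{ibp} with $n=1$ and $\Theta=Y$. By \eqref{Y} and \eqref{Yf}, the integral on the right of \eqref{ibp} is
\[
\lessapprox\eta\int_J\Big(\frac{\omega_1(u+W,\ell)}r+\frac{m_0}{\ell W}+\Big(S\sigma\cA+\frac1\ell\Big)m_1\Big)\dd s\lessapprox\eta\Delta_*\cA,
\]
where we used \eqref{i2} and \eqref{pay}. A boundary term at $t$ occurs only if $t\le4S$, and then it is $\lessapprox\eta/(\ell S)\lesssim\eta\cA/\ell$. A boundary term at $1$ occurs only if $S=1$. It is then $O(|a|)$, and $\Delta_*=1$.
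\end{proof}

\begin{lemma}\label{dR}
For $x\in\Omega^j_t$ we have $|\delta\mathcal R|\le C(\eps+\eta)S^{-\kappa}t^{-1+\kappa}$.
\end{lemma}

\begin{proof}
Since $\jp{x_0}\lesssim W\jp{x_0+w}$, the term $\mathcal N_0$ and its derivatives in $(a,b,b_w)$ are $O(\eps\jp{x_0}^{-2})$. By Taylor's formula,
\begin{gather*}
|\mathcal N_1|+W|\pa_b\mathcal N_1|\lesssim W^{\gamma-\beta}|a|,\qquad|\pa_a\mathcal N_1|\lesssim W^{\gamma-\beta},\\
|\pa_a\mathcal N_2|+|\pa_b\mathcal N_2|\lesssim W^{\gamma-\beta-1}(|a|+|b|).
\end{gather*}
Therefore $|\delta(\mathcal N-\mathcal N_0)|$ is at most a constant times
\[
W^{\gamma-\beta}\Big(|a||\delta b_w|+|b_w||\delta a|+\frac{(|a|+|b|)(|\delta a|+|\delta b|)}W+|\delta(I-\bar I)|\Big).
\]
Use \eqref{ab}, Lemmas \ref{ints} and \ref{var}, and $\mathbf 1_{t\le4S}\,\ell^{-2}\lesssim\Delta\cA$. We obtain
\[
|\delta\mathcal N|\lessapprox\Delta_*\big(\eps\jp{x_0}^{-2}+\eta W^{\gamma-\beta}\cA\big).
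\]

Parametrize the contour in \eqref{R} by $v=\re w$. Then $\int\jp{x_0}^{-2}\dd v\lesssim1/t$ and $\int W^{\gamma-\beta}W_S^{\beta-1}\dd v\lesssim\ell^\gamma$. Moreover $W^{\gamma-\beta}W_S^\beta\le\ell^{\gamma+\kappa}|v|^{-\kappa/2}$. By the rearrangement inequality,
\[
\int_1^t\!\!\int_\R\frac{|v|^{-\kappa/2}}{s\,r}\dd v\dd s\le\int_1^t\!\!\int_\R\frac{|v|^{-\kappa/2}\dd v\dd s}{s(1+(t-s)|v|)}\lesssim\int_1^t\frac{(t-s)^{\kappa/2-1}}s\dd s\lesssim t^{-1+\kappa}.
\]
Thus
\begin{equation}\label{intA}
\int_\R W^{\gamma-\beta}\cA\dd v\lessapprox t^{-1+\kappa}.
\end{equation}
The lemma follows, since $S^{C\kappa}\Delta_*\le S^{-\kappa}$ for small $\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonlin}]
The case $t=1$ is immediate from \eqref{data}. Let $t>1$, and let $\chi$ be smooth, with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

First let $E$ be any complex field with small strong norm $\eta$. Put $E_n=\chi(2^{-n}s)E$ for $n\ge-1$, so that $E_{-1}=0$ and $E_n=E$ for large $n$. By Lemma \ref{weights}, Lemma \ref{dR} applies on the segment from $E_{n-1}$ to $E_n$, with $S=\max(1,2^{n-1})$. Also $|\mathcal R(0)|\lesssim\eps/t$. Summing in $n$ gives
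\begin{equation}\label{ball}
|\mathcal R(E)|\le C(\eps+\eta^2)\,t^{-1+\kappa}.
\end{equation}
With Lemma \ref{rep}, this proves the first bound.

For the second, write $E-\widetilde E=F_1+F_2$ with $F_1=\chi(4s/t)(E-\widetilde E)$. Both pieces have strong norm at most $C_3\sqrt\eps$. On the support of $F_1$ we have $\sigma\ge1/2$, so \eqref{scal} gives $\|F_1\|_\st\lesssim\|E-\widetilde E\|_\wk$.

By \eqref{ball}, the holomorphic function $\zeta\mapsto\mathcal R(\widetilde E+\zeta F_1)$ is $O(\eps t^{-1+\kappa})$ on the disc of radius $2C_3\sqrt\eps/\|F_1\|_\st\ge2$. The Schwarz lemma gives
\[
|\mathcal R(\widetilde E+F_1)-\mathcal R(\widetilde E)|\lesssim\sqrt\eps\,t^{-1+\kappa}\|E-\widetilde E\|_\wk .
\]
Finally, apply Lemma \ref{dR} with $S=\max(1,t/4)$ on the segment from $\widetilde E+F_1$ to $E$, whose direction is $F_2$. It gives the same bound for $\mathcal R(E)-\mathcal R(\widetilde E+F_1)$.
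\end{proof}

\section{Estimate of the asymptotic behavior}

Let $(f,E)$ be the solution \eqref{sol}, and take $j=\infty$. All variables in this section are real.

\begin{lemma}\label{rem}
$\|\mathcal GQ(t)\|_{L^\infty(\R)}\le C\eps\,t^{-1/\beta-\kappa}$.
\end{lemma}

\begin{proof}
We may assume $t\ge4$. Proposition \ref{nonlin} and Cauchy's estimate give
\begin{equation}\label{Rreal}
|R[\psi](s)|+\ell_s|\pa_xR[\psi](s)|\lesssim\eps\|\psi\|s^{-1+\kappa}.
\end{equation}
Also $|f(t,x,w+b)|\lesssim|f_0(X(1),X'(1))|+W^{-2-\beta}|b-a|$. Use \eqref{ab} and \eqref{intA} with $S=\max(1,t/4)$. If $|\varphi|\lesssim\jp v$, we get $|M[\varphi](t)|\lesssim\eps t^{C\kappa}/\ell_t$, and this holds at every time. Since $|E(s,x)|\lesssim\eps s^{6\kappa}/(\ell_s+|x|)$, for $p=1/(2\kappa)$ we have
\begin{equation}\label{quad}
\|E^2(s)\|_{L^p}+\|(EM[\varphi])(s)\|_{L^p}\lesssim\eps s^{C\kappa-2/\beta}.
\end{equation}

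Let $\pa$ stand for $\pa_x$ or $|D|$. By Lemmas \ref{green} and \ref{mult}, for $\tau\ge1$, $n\in\{1,2\}$ and $1\le q\le\infty$,
\begin{gather*}
\|\pa^nG(\tau)\|_{L^q\to L^\infty}+\|\pa^n\pa_\tau G(\tau)\|_{L^q\to L^\infty}\lesssim\tau^{-(n+1/q)/\beta},\\
\|\pa LG(\tau)\|_{L^\infty\to L^\infty}\lesssim\tau^{-1-1/\beta}.
\end{gather*}
The bound $\|\pa G(\tau)\|_{L^\infty\to L^\infty}\lesssim\tau^{-1/\beta}$ also holds for $\tau\le1$. So the times $s\in[t-1,t]$ contribute $O(\eps t^{-1+\kappa})$ to $\mathcal GQ$, which is acceptable.

For the remaining times let $\psi_t=v^2/(1+v^2/\ell_t^2)$. In $D_{1/2}$ we have $|\ell_t^2+v^2|\gtrsim\ell_t^2+|v|^2$. Hence $\|v^2-\psi_t\|\lesssim\ell_t^{-\gamma}$ and $\|v\psi_t\|\lesssim\ell_t^{1-\gamma}$. Write
\[
\pa_xQ_1+|D|Q_2=H+\pa_xR[v^2-\psi_t]-\tfrac12\pa_xE^2,\qquad H=\pa_xR[\psi_t-1]-2|D|R[v].
\]
By \eqref{Rreal}, the second term contributes $O(\eps t^\kappa\ell_t^{-1-\gamma})$. The right side of \eqref{quad} is integrable in $s$, so the third term contributes $O(\eps t^{-(1+2\kappa)/\beta})$. Both are acceptable, since $\gamma=4\kappa$ and $\beta<2$.

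For $H$ we use $G=LG-\pa_\tau^2G$:
\[
\int_1^{t-1}G(t-s)H\dd s=\int_1^{t-1}LG\,H\dd s+\big[\pa_\tau G\,H\big]_{s=1}^{s=t-1}-\int_1^{t-1}\pa_\tau G\,\pa_sH\dd s .
\]
The first integral and the term at $s=t-1$ are $O(\eps t^{-1+\kappa})$. The term at $s=1$ is $O(\eps t^{-2/\beta})$, because the moments of $f_0$ lie in $L^1$. By \eqref{mom},
\[
\pa_sH=-\pa_x^2R[v\psi_t-v]+2|D|\pa_xR[v^2]+\pa_x(EM[\psi_t'])-2|D|(EM[1]).
\]
The last two terms are treated with \eqref{quad}, as before. For the first two, put both derivatives on the kernel when $s\le t/2$, and put one $\pa_x$ on $R$ when $s\ge t/2$. By \eqref{Rreal} they contribute $O(\eps\ell_t^{1-\gamma}t^\kappa\ell_t^{-2})$, which is acceptable.
\end{proof}

\begin{proof}[Proof of {\rm(i)--(iii)} in Theorem \ref{thm}]
(i) Cauchy's estimates and \eqref{sol} give
\[
\|\pa_x^nE^{\rm hom}\|_{L^\infty}+\|\pa_x^n\mathcal GQ\|_{L^\infty}\le C_n\eps\,t^{6\kappa}\ell_t^{-n-1}.
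\]
This suffices for $t\le4$. Let $t\ge4$. Since $|\widehat E_0|+|\widehat j_0|\lesssim\eps$, Fourier inversion and \eqref{G} remove the factor $t^{6\kappa}$ for $E^{\rm hom}$. For $\mathcal GQ$, interpolate between Lemma \ref{rem} and the above bound at order $7n$.

(ii) By Lemma \ref{rem} it is enough to consider $E^{\rm hom}$. Let $\tau=t-1$ be the original time. With $k=p\tau^{-1/\beta}$,
\[
\tau^{1/\beta}E^{\rm hom}(t,\tau^{1/\beta}y)=\frac1{2\pi}\int_\R e^{ipy}\Big(\pa_\tau G(\tau,|k|)\widehat E_0(k)+G(\tau,|k|)\big(2|k|\widehat E_0(k)-\widehat j_0(k)\big)\Big)\dd p .
\]
The numbers $\widehat E_0(0)$ and $\widehat j_0(0)$ are real, and $\widehat E_0(0)-i\widehat j_0(0)=A$. The claim follows, uniformly in $y$, from \eqref{G}, \eqref{Glim} and dominated convergence.

(iii) Regard $a$ and $b$ as functions of $(t,x_0,w)$, with $x=x_0+tw$. Bijectivity was shown in the proof of Lemma \ref{rep}. In particular, every real characteristic on $[1,t]$ is one of the solutions in Lemma \ref{char}. By \eqref{Y}, $|b|\lesssim\eps t^{-1/2}$.

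Differentiating \eqref{bvp} in $w$ at fixed $x_0$ gives the solution $ty_1/y_1(t)$ of $y''=hy$. So $w\mapsto w+a(t,x_0,w)$ has derivative $t/y_1(t)$, and it is $2$-Lipschitz.

Let $t'\ge t$, and let $X$ solve \eqref{bvp} with parameters $(t',x_0,w)$. By \eqref{Y}, $X(t)=x_0+tw'$ with $|w'-w|\lesssim\eps t^{-1/2}$. Therefore $w+a(t',x_0,w)=w'+a(t,x_0,w')$, and
\[
|a(t',x_0,w)-a(t,x_0,w)|\le2|w'-w|\lesssim\eps t^{-1/2}.
\]
So $a$ converges at this rate to a limit $a_\infty$. Let $F_0=\mu+f_0$ and $f_\infty=F_0(x_0+w+a_\infty,w+a_\infty)-\mu(w)$. We have
\[
f(t,x_0+tw,w+b)=F_0(x_0+w+a,w+a)-\mu(w+b).
\]
Since $|\nabla F_0|+|\mu'|\lesssim\jp v^{-2-\beta}$, this gives (iii) after undoing the time translation.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BMM1} J. Bedrossian, N. Masmoudi, C. Mouhot, {\it Landau damping in finite regularity for unconfined systems with screened interactions}, Comm. Pure Appl. Math. 71:537--576, 2018.
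\bibitem{BMM2} J. Bedrossian, N. Masmoudi, C. Mouhot, {\it Linearized wave-damping structure of Vlasov--Poisson in $\R^3$}, arXiv:2007.08580.
\bibitem{CHL} S.-H. Choi, S.-Y. Ha, H. Lee, {\it Dispersion estimates for the two-dimensional Vlasov--Yukawa system with small data}, J. Differential Equations 250:515--550, 2011.
\bibitem{GS1} R. Glassey, J. Schaeffer, {\it Time decay for solutions to the linearized Vlasov equation}, Transport Theory Statist. Phys. 23:411--453, 1994.
\bibitem{GS2} R. Glassey, J. Schaeffer, {\it On time decay rates in Landau damping}, Comm. Partial Differential Equations 20:647--676, 1995.
\bibitem{HNR1} D. Han-Kwan, T. T. Nguyen, F. Rousset, {\it Asymptotic stability of equilibria for screened Vlasov--Poisson systems via pointwise dispersive estimates}, Ann. PDE 7, 2021.
\bibitem{HNR2} D. Han-Kwan, T. T. Nguyen, F. Rousset, {\it On the linearized Vlasov--Poisson system on the whole space around stable homogeneous equilibria}, Comm. Math. Phys. 387:1405--1440, 2021.
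\bibitem{HNX} L. Huang, Q.-H. Nguyen, Y. Xu, {\it Nonlinear Landau damping for the 2D Vlasov--Poisson system with massless electrons around Penrose-stable equilibria}, arXiv:2206.11744.
\bibitem{HRV} H. J. Hwang, A. Rendall, J. J. L. Vel\'azquez, {\it Optimal gradient estimates and asymptotic behaviour for the Vlasov--Poisson system with small initial data}, Arch. Ration. Mech. Anal. 200:313--360, 2011.
\bibitem{IRW} M. Iacobelli, S. Rossi, K. Widmayer, {\it On the stability of vacuum in the screened Vlasov--Poisson equation}, arXiv:2410.17978.
\bibitem{IN} A. D. Ionescu, Q.-H. Nguyen, {\it Nonlinear Landau damping for the unconfined Vlasov--Poisson system in 2D}, arXiv:2609.28251.
\bibitem{IPWW1} A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, {\it Nonlinear Landau damping for the Vlasov--Poisson system in $\R^3$: the Poisson equilibrium}, Ann. PDE 10, Paper No. 2, 2024.
\bibitem{IPWW2} A. D. Ionescu, B. Pausader, X. Wang, K. Widmayer, {\it On the stability of homogeneous equilibria in the Vlasov--Poisson system on $\R^3$}, arXiv:2305.11166.
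\bibitem{MV} C. Mouhot, C. Villani, {\it On Landau damping}, Acta Math. 207:29--201, 2011.
\bibitem{NWZ} Q.-H. Nguyen, D. Wei, Z. Zhang, {\it A new proof of nonlinear Landau damping for the 3D Vlasov--Poisson system near Poisson equilibrium}, arXiv:2411.18408.
\bibitem{W} D. Wei, {\it Nonlinear stability of the one dimensional screened Vlasov Poisson equation}, arXiv preprint, November 2024.
\end{thebibliography}
\end{document}
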